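\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Tight Lower Bound on Truthfulness\\ for Two Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best approximation ratio that a deterministic truthful mechanism can obtain with subexponential communication in a combinatorial auction with two submodular bidders. The answer is $2$, the ratio of selling all $m$ items as one bundle. For every $\epsilon>0$, a ratio of $2-\epsilon$ requires $2^{\Omega(m)}$ bits, whereas non-truthful protocols obtain $4/3$ with polynomial communication. We make no structural assumption about the mechanism. The bound is also tight for the larger class of XOS valuations, where the best published lower bound was about $1.34$.

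We then turn to randomized mechanisms. We give a universally truthful mechanism for two submodular bidders with polynomial communication and ratio $1+1/\sqrt2\approx1.71$ in expectation. Thus randomness provably helps in this setting. We also show that no such mechanism can obtain $2-\epsilon$ with probability close to one.
\end{abstract}

\section{Introduction}

\subsection{Truthfulness and Efficiency in Algorithmic Mechanism Design}

\emph{Algorithmic Mechanism Design}~\cite{NR} studies optimization problems whose input is held by selfish players. A solution has to meet two requirements. It must be \emph{truthful}, so that no player gains by lying, and it must be \emph{efficient}, so that it can be carried out. A basic aim of the field is to find out how much is lost by imposing both.

The standard test case is the \emph{combinatorial auction}. A set of $m$ items is divided among $n$ bidders, each with a private value for every bundle, and the goal is to maximize the sum of the values. A valuation has exponential size, so efficiency is measured by the number of bits the bidders send~\cite{NS}. A lower bound in this model applies to value queries, demand queries and all other queries with short answers, regardless of running time.

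For \emph{submodular} bidders each requirement is easy to meet alone. The VCG mechanism is truthful and optimal, but it needs exponential communication~\cite{NS}. Non-truthful protocols with polynomial communication obtain the ratio $4/3$ for two bidders and $e/(e-1)$ for any number of bidders~\cite{DS06,Feige}, and these constants can be improved further~\cite{FV}. With both requirements, the best ratio known for a deterministic mechanism with two bidders is $2$. It is obtained by a second-price auction for the bundle of all items, which looks at a single number from each bidder.

\begin{quote}
Can a deterministic truthful mechanism with polynomial communication do better than selling everything to one of the two bidders?
\end{quote}

\subsection{Our Results}

Our main result, Theorem~\ref{thm-det}, says that it cannot. For every fixed $\epsilon>0$, a deterministic truthful mechanism for two submodular bidders with ratio $2-\epsilon$ must communicate $2^{\Omega(m)}$ bits.

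\begin{quote}
For two submodular bidders, the second-price auction for the bundle of all items is optimal among deterministic truthful mechanisms with subexponential communication.
\end{quote}

The same conclusion follows for every larger class of monotone valuations, in particular for XOS valuations (maxima of additive functions). Since $e/(e-1)<2$, the theorem separates deterministic truthful mechanisms from non-truthful protocols for submodular bidders, for every $n\ge2$.

Randomness changes the answer. Theorem~\ref{thm-upper} gives a universally truthful mechanism for two submodular bidders with ratio $1+1/\sqrt2$. It uses $O(m)$ value queries and one demand query per bidder. Its guarantee holds in expectation, and Theorem~\ref{thm-rand} shows that no ratio below $2$ can be guaranteed with probability close to one.

\paragraph{The technique.}
We do not characterize truthful mechanisms. We use one special item and many ordinary items, and we combine three observations.

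\begin{enumerate}
\item The values of the ordinary items are drawn as in the two-envelope paradox. To beat the ratio $2$ on these items, \emph{each} bidder must receive a bundle that is correlated with the other's private values. We call such a bundle \emph{informed}.

\item We hide in Alice's valuation a small bonus for informed bundles, which she loses if she takes the special item. The bonus moves the value at which she starts to buy that item. With little communication, the prices offered to Bob cannot react to the bonus. Hence the special item is sometimes left unsold.

\item When the special item is unsold, the ordinary items must supply the welfare, so Bob's bundle is informed too. We can then repeat the argument for Bob.
\end{enumerate}

Each round raises one of the two values for the special item by at least a constant. After constantly many rounds this item is too valuable to be left unsold, which is a contradiction.

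\subsection{Related Work}

Mu'alem and Schapira~\cite{MS} used weak monotonicity and Yao's principle to prove lower bounds for truthful mechanisms with unlimited resources, most notably for scheduling on $n$ unrelated machines. They asked for tight bounds, and also for lower bounds that apply to \emph{efficient} truthful mechanisms. For scheduling, the deterministic ratio is now known to be $n$~\cite{CKK} and the randomized ratio to be $n/2+o(n)$~\cite{ACKKS,WXZ}. We address the second question.

\paragraph{Restricted mechanisms.}
One approach is to show that truthful mechanisms resemble VCG. In auctions it has needed extra assumptions, such as allocating all items~\cite{LMN,DSun} or invariance under scaling~\cite{DN}. Strong lower bounds are also known for VCG-based mechanisms~\cite{QW}, for value queries~\cite{DV}, and for protocols in which truthful play is dominant against arbitrary behaviour of the others~\cite{DRV,Qiu}. We need none of these restrictions.

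\paragraph{Unrestricted mechanisms.}
The closest work is the following. Dobzinski~\cite{Dob} proved that a truthful mechanism with little communication can present only few different price menus to a bidder. We rely on this idea, and Lemma~\ref{lem-menus} is a version of his result. He deduced that two-bidder mechanisms yield simultaneous protocols. Assadi, Khandeparkar, Saxena and Weinberg~\cite{AKSW} used this reduction to prove a lower bound of $240/179\approx1.34$ for two XOS bidders, even for universally truthful mechanisms. This route is limited by the simultaneous protocol of Braverman, Mao and Weinberg~\cite{BMW}, which has ratio $32/23$.

Ron, Thomas, Weinberg and Zhang~\cite{RTWZ} obtained larger bounds by admitting single-minded bidders. They proved a bound of $(1+\sqrt5)/2$ for two bidders who are XOS or single-minded, which Theorem~\ref{thm-det} raises to the tight value $2$. They also proved a bound of $1+\sqrt3$ for three bidders who are subadditive or single-minded, and asked for separations for submodular valuations.

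For many submodular bidders, a universally truthful $O((\log\log m)^2)$-approximation is known~\cite{AKS}.

\subsection{Open Questions}
\begin{itemize}
\item Our bound is tight only for two bidders. We do not determine the best deterministic ratio for many submodular bidders, where the known mechanisms lose a factor close to $\sqrt m$~\cite{QW}.
\item We do not know whether $1+1/\sqrt2$ is the best universally truthful ratio for two submodular bidders.
\end{itemize}

\subsection{The Organization of the Paper}
Section~\ref{sec-prelim} gives the model and two known tools. Section~\ref{sec-lower} proves the lower bounds. The randomized mechanism is in Appendix~\ref{app-upper}.

\section{Preliminaries}\label{sec-prelim}

There is a set $M$ of $m$ items. A \emph{valuation} is a monotone function $v:2^M\to\mathbb R_+$ with $v(\emptyset)=0$. We write $v(x\mid S)=v(S\cup\{x\})-v(S)$. The valuation is \emph{submodular} if $v(x\mid S\cup\{y\})\le v(x\mid S)$ for all $S$ and all distinct $x,y\notin S$. Let $\mathcal V$ be the set of submodular valuations with values in $\{0,1,\dots,4^m\}$. A lower bound for $\mathcal V$ applies to every larger domain.

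The two bidders are Alice, with valuation $v\in\mathcal V$, and Bob, with valuation $u\in\mathcal V$. A deterministic \emph{mechanism} maps their reports to disjoint bundles $S,T$ and to two payments. Items may stay unsold. A bidder's \emph{utility} is her value minus her payment. The mechanism is \emph{truthful} if, for every report of the other bidder, reporting the true valuation maximizes utility. The \emph{welfare} is $v(S)+u(T)$, and $\OPT$ is its maximum over all allocations. The mechanism has \emph{ratio} $\rho$ if its welfare is always at least $\OPT/\rho$.

The mechanism \emph{uses $C$ bits} if there is a deterministic two-party protocol of length at most $C$ whose transcript determines the bundles and the payments. This is the model of~\cite{Dob,RTWZ}. A \emph{universally truthful} mechanism using $C$ bits is a probability distribution over deterministic truthful mechanisms using $C$ bits. Its ratio refers to its expected welfare.

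\medskip
Fix a deterministic truthful mechanism and a report $u$ of Bob. By truthfulness, Alice's payment is smallest when she reports the zero valuation. We subtract this amount from all her payments, which does not affect her incentives. Her \emph{menu} $p_u$ is then defined as follows: $p_u(S)$ is the least payment over all reports that give her a superset of $S$, or $\infty$ if there is no such report. The menu is monotone and $p_u(\emptyset)=0$. By truthfulness and monotonicity of $v$, her utility equals
\[
\max_S\ \bigl(v(S)-p_u(S)\bigr),
\]
and the bundle she receives attains this maximum. Bob's menus are defined in the same way.

The next lemma and its proof are adapted from Dobzinski~\cite{Dob}. We treat one price threshold at a time, so that the bound does not depend on the number of distinct prices.

\begin{lemma}\label{lem-menus}
Suppose that a deterministic truthful mechanism uses $C$ bits, and let $0\le\pi<2^m$. As $u$ ranges over $\mathcal V$, the family $\mathcal E(u)=\{S:p_u(S)>\pi\}$ takes at most $2^{2C}$ values.
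\end{lemma}

\begin{proof}
Each such family $\mathcal E$ is closed under supersets and does not contain $\emptyset$. Let $f(S)=0$ for $S\in\mathcal E$ and $f(S)=2^{-|S|}$ otherwise, and put $v_{\mathcal E}=4^m(1-f)$. Adding an item to $S$ multiplies $f(S)$ by at most $1/2$. Hence $f(S\cup\{x\})+f(S\cup\{y\})\le f(S)$ for $x,y\notin S$, and so $v_{\mathcal E}\in\mathcal V$. Bundles outside $\mathcal E$ have value at most $4^m-2^m<4^m-\pi$. Therefore Alice's utility with $v_{\mathcal E}$ is below $4^m-\pi$ if and only if every bundle of $\mathcal E$ costs more than $\pi$.

Label $u$ by the transcripts on the two inputs $(0,u)$ and $(v_{\mathcal E(u)},u)$. Suppose that $u$ and $u'$ have the same label. By the rectangle property of protocols, the input $(v_{\mathcal E(u)},u')$ has the same transcript as $(v_{\mathcal E(u)},u)$. The payments for the zero report also agree. So Alice has the same utility on these two inputs, and it is below $4^m-\pi$. This gives $\mathcal E(u)\subseteq\mathcal E(u')$, and equality follows by symmetry. There are at most $2^{2C}$ labels.
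\end{proof}

We also use the standard bound for the index problem (see~\cite{KNR}).

\begin{lemma}\label{lem-index}
Let $G\in\{0,1\}^N$ and $j\in[N]$ be uniform and independent, and let $\mu$ be a function with at most $2^D$ values. The laws of $(j,\mu(G))$ given $G_j=0$ and given $G_j=1$ have total variation distance at most $\sqrt{2D/N}$.
\end{lemma}

\begin{proof}
Call the distance $\xi$, and measure information in nats. The bits of $G$ are independent, so
\[
I\bigl(G_j;\,j,\mu(G)\bigr)=\frac1N\sum_{\ell=1}^N I\bigl(G_\ell;\mu(G)\bigr)\le\frac{H(\mu(G))}{N}\le\frac DN.
\]
Each of the two laws is at distance $\xi/2$ from their average. By Pinsker's inequality the left side is at least $\xi^2/2$.
\end{proof}

\section{Lower Bounds for Two Submodular Bidders}\label{sec-lower}

Subsection~\ref{sub-setting} constructs the hard instances, which do not depend on the mechanism. Subsection~\ref{sub-det} treats deterministic mechanisms, and Subsection~\ref{sub-rand} extends the bound by Yao's principle.

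\subsection{The Setting}\label{sub-setting}

Fix $\epsilon\in(0,1)$, and let $k=\lceil21/\epsilon\rceil$ and $\gamma=1/k$. We write $M=U\cup\{\star\}$, where $\star$ is the special item and $U$ consists of $s=m-1$ ordinary items. For $f,g\in\mathbb R^U$ let $\ip fg=\frac1s\sum_{x\in U}f_xg_x$. For $S\subseteq M$ let $\one_S$ be the indicator vector of $S\cap U$, and let $\one=\one_U$. We write $t_+=\max\{t,0\}$, and we apply functions to vectors coordinatewise.

\paragraph{Values of an ordinary item.}
We use a truncated two-envelope distribution (compare~\cite{Broome}). Let $Z=2\sum_{d=0}^{k-1}k^{-d}$ and $\kappa=Z/(k(k+1))$. For every $d\in\{0,\dots,k-1\}$, the random pair $(A,B)$ takes each of the two values
\[
(\kappa k^d,\ \kappa k^{d+1})\qquad\text{and}\qquad(\kappa k^{d+1},\ \kappa k^d)
\]
with probability $k^{-d}/Z$. The distribution is symmetric, and its largest value is $K=\kappa k^k$. Summing over $d$ gives
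\begin{equation}\label{eq-means}
\E A=\E B=1,\qquad \E\max\{A,B\}=\frac{2k}{k+1}\ge2-2\gamma .
\end{equation}

Let $\phi(t)=\E[B\mid A=t]$. Given $A=t$ with $\kappa<t<K$, the value $B$ is $t/k$ with probability $k/(k+1)$ and $tk$ otherwise. So $\phi(t)=t$. Also $\phi(\kappa)>\kappa$. Hence
\begin{equation}\label{eq-mart}
\E\,(A-\phi(A))_+\le K\Pr[A=K]=\frac1{k+1}\le\gamma .
\end{equation}
Thus the two values always differ by a factor of $k$, yet, apart from the two extreme values, each bidder expects the other's value to equal her own.

\paragraph{Hiding bonuses in a submodular function.}
Call vectors $\chi^1,\dots,\chi^N\in[-K,K]^U$ \emph{nearly orthogonal} if $|\ip{\chi^\ell}{\chi^{\ell'}}|\le\gamma^2/8$ whenever $\ell\ne\ell'$. Let
\[
c=\frac{\gamma^2}{128K^4},\qquad h(t)=c\bigl((t-\gamma/2)_+\bigr)^2 .
\]

\begin{lemma}\label{lem-submod}
Let $\chi^1,\dots,\chi^N$ be nearly orthogonal and let $F\in\{0,1\}^N$. Then
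\begin{equation}\label{eq-psi}
\Psi(S)=\frac{|S|}s-\frac{|S|^2}{4s^2}+\sum_{\ell=1}^NF_\ell\,h\bigl(\ip{\one_S}{\chi^\ell}\bigr),\qquad S\subseteq U,
\end{equation}
is a submodular valuation on $U$ with values at most $2$.
\end{lemma}

\begin{proof}
Fix $S$. Let $L$ be the set of indices with $\ip{\one_S}{\chi^\ell}>\gamma/2$, and let $\chi=\sum_{\ell\in L}\chi^\ell$. By the Cauchy--Schwarz inequality,
\[
|L|^2\gamma^2/4\ \le\ \ip{\one_S}{\chi}^2\ \le\ \ip\chi\chi\ \le\ |L|K^2+|L|^2\gamma^2/8 .
\]
So at most $J=8K^2/\gamma^2$ terms of the sum in~(\ref{eq-psi}) are nonzero at any one set.

Adding an item changes each argument of $h$ by at most $K/s$. The derivative $h'$ is $2c$-Lipschitz, and $|h'|\le2cK$ on $[-K,K]$. A marginal value of the sum involves two sets, so its absolute value is at most $2J\cdot2cK\cdot K/s=1/(4s)$. A mixed second difference involves four sets, so its absolute value is at most $4J\cdot2c(K/s)^2=1/(2s^2)$.

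The first two terms of~(\ref{eq-psi}) have marginal values in $[1/(2s),1/s]$ and mixed second differences equal to $-1/(2s^2)$. Hence $\Psi$ is submodular and its marginal values lie in $[1/(4s),5/(4s)]$. Finally, $\Psi(\emptyset)=0$.
\end{proof}

\paragraph{The random instances.}
Put
\[
\Delta=\frac{c\gamma^3}8,\quad R=\Bigl\lceil\frac{20}\Delta\Bigr\rceil,\quad \eta=\frac{4^{-R}}{11},\quad Q=\frac{12}{\eta},\quad N=\Bigl\lfloor\exp\Bigl(\frac{\gamma^4s}{512K^4}\Bigr)\Bigr\rfloor .
\]
The first four numbers depend only on $\epsilon$, and $\Delta\le\gamma$. We make the following random choices.

\begin{enumerate}
\item For each $x\in U$, draw $(\alpha_x,\beta_x)$ as an independent copy of $(A,B)$.
\item Draw $i,j\in[N]$ uniformly and independently. Alice's \emph{list} is $\beta^1,\dots,\beta^N$, where $\beta^i=\beta$ and the other entries are independent samples from the law of $\beta$ given $\alpha$. Bob's list is $\alpha^1,\dots,\alpha^N$, where $\alpha^j=\alpha$ and the other entries are independent samples from the law of $\alpha$ given $\beta$.
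\item Draw $F,G\in\{0,1\}^N$ and $\theta,\theta'\in\{0,\frac1Q,\dots,\frac{Q-1}Q\}$ uniformly and independently.
\end{enumerate}

From these choices we define an instance $\mathcal I_{\sigma\tau}(r,r')$ for all $\sigma,\tau\in\{0,1\}$ and $r,r'\in\{0,\dots,R\}$. Overwrite $F_i$ by $\sigma$ and $G_j$ by $\tau$, and let
\[
a=2\gamma+(r+\theta)\Delta,\qquad b=2\gamma+(r'+\theta')\Delta .
\]
Let $\Psi$ be the function~(\ref{eq-psi}) with bits $F$ and vectors $\chi^\ell=\phi(\alpha)-\beta^\ell$. Let $\Psi'$ be the function~(\ref{eq-psi}) with bits $G$ and vectors $\phi(\beta)-\alpha^\ell$. If a bidder's vectors are not nearly orthogonal, we omit the sum in~(\ref{eq-psi}) for that bidder. The valuations are
\[
v(S)=\ip{\one_S}\alpha+\begin{cases}a&\star\in S\\ \gamma\Psi(S)&\star\notin S,\end{cases}
\qquad
u(T)=\ip{\one_T}\beta+\begin{cases}b&\star\in T\\ \gamma\Psi'(T)&\star\notin T.\end{cases}
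\]

The function $v$ is monotone and submodular on the sets that contain $\star$, and also on those that do not. The marginal value of $\star$ is $a-\gamma\Psi(S)$, which is nonnegative and nonincreasing in $S$. So $v$ is a submodular valuation, and so is $u$. All values are at most $K+21$.

\begin{remark}
All these values are integer multiples of $1/(D_0s^2)$, for an integer $D_0$ that depends only on $\epsilon$. We give the mechanism the valuations multiplied by $D_0s^2$, which lie in $\mathcal V$ for large $m$, and we divide its prices by the same factor. For large $m$, Lemma~\ref{lem-menus} then applies to any constant threshold.
\end{remark}

Call the random choices \emph{typical} if each bidder's vectors are nearly orthogonal and
\[
\ip\one\alpha,\ \ip\one\beta\le1+\gamma,\qquad \ip\one{\max\{\alpha,\beta\}}\ge2-3\gamma,
\]
\[
\ip\one{(\alpha-\phi(\alpha))_+},\ \ip\one{(\beta-\phi(\beta))_+}\le2\gamma .
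\]
This has probability $1-o(1)$ as $m\to\infty$. The displayed conditions follow from~(\ref{eq-means}), (\ref{eq-mart}) and the law of large numbers. Given $\alpha$, the entries of Alice's list are independent and identically distributed. So for $\ell\ne\ell'$ the products $\chi^\ell_x\chi^{\ell'}_x$ are independent over $x$, have mean zero and lie in $[-K^2,K^2]$. By Hoeffding's inequality, her vectors fail to be nearly orthogonal with probability at most $2N^2\exp(-\gamma^4s/(128K^4))=o(1)$. The same holds for Bob.

\begin{definition}
A bundle $S$ of Alice is \emph{informed} if $\ip{\one_S}{\phi(\alpha)-\beta}\ge\gamma$. A bundle $T$ of Bob is \emph{informed} if $\ip{\one_T}{\phi(\beta)-\alpha}\ge\gamma$.
\end{definition}

The next lemma contains everything we need from the approximation guarantee.

\begin{lemma}\label{lem-approx}
Suppose that the random choices are typical and that the allocation $(S,T)$ has welfare at least $\OPT/(2-\epsilon)$.
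\begin{enumerate}
\item[(i)] If $\star$ is unsold, or if $r=r'=0$, then both $S$ and $T$ are informed.
\item[(ii)] If $\star$ is unsold, then $a,b<6$.
\item[(iii)] If $a\ge20$ and $b<7$, then $\star\in S$. The same holds with the bidders exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\OPT\ge2-3\gamma+\max\{a,b\}\ge2-\gamma$.

(i) By symmetry, suppose that $S$ is not informed. Since $S$ and $T$ are disjoint,
\[
\ip{\one_S}\alpha+\ip{\one_T}\beta\le\ip\one\beta+\ip{\one_S}{\alpha-\phi(\alpha)}+\ip{\one_S}{\phi(\alpha)-\beta}\le1+4\gamma .
\]
In both cases of (i), the remaining term of each valuation is at most $3\gamma$. So the welfare is at most $1+10\gamma$. As $21\gamma\le\epsilon$, we have $(2-\epsilon)(1+10\gamma)<2-\gamma$, a contradiction.

(ii) The welfare is at most $2(1+\gamma)+4\gamma<3$, so $\OPT<6$.

(iii) If $\star\notin S$, the welfare is at most $2(1+\gamma)+2\gamma+b<10$, while $\OPT\ge20$.
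\end{proof}

\subsection{A Lower Bound for Truthful Deterministic Mechanisms}\label{sub-det}

\begin{theorem}\label{thm-det}
For every $\epsilon\in(0,1)$ there is $c_\epsilon>0$ such that, for all sufficiently large $m$, every deterministic truthful mechanism for two bidders with valuations in $\mathcal V$ and with ratio $2-\epsilon$ uses at least $2^{c_\epsilon m}$ bits.
\end{theorem}

\begin{proof}
We use only the following consequence of the approximation guarantee.
\begin{quote}
$(*)$ For all $\sigma,\tau,r,r'$, the probability that the welfare on $\mathcal I_{\sigma\tau}(r,r')$ is below $\OPT/(2-\epsilon)$ is at most $\eta/2$.
\end{quote}
Suppose that the mechanism uses $C$ bits. Let $\lambda=\Delta/Q$, let $P$ be the least multiple of $\lambda$ that is at least $K+21$, and let $D=2C(P/\lambda+1)$. We derive a contradiction from the assumption
\begin{equation}\label{eq-small}
\sqrt{2D/N}\le\eta/2 .
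\end{equation}
This proves the theorem, because $P$, $\lambda$ and $\eta$ are constants and $N=2^{\Omega(m)}$.

Alice's \emph{threshold} for the special item is
\[
t=\max_{S\not\ni\star}\bigl(v(S)-p_u(S)\bigr)-\max_{S\ni\star}\bigl(\ip{\one_S}\alpha-p_u(S)\bigr),
\]
which may be $+\infty$. She receives $\star$ if $a>t$, and she does not if $a<t$. The threshold does not depend on $r$ or $\theta$. As $\theta$ varies, $a$ takes $Q$ values at spacing $\lambda$. Therefore
\begin{equation}\label{eq-ties}
\Pr[a=t]\le1/Q,\qquad\Pr\bigl[\,|a-t|\le\lambda\,\bigr]\le3/Q .
\end{equation}
Bob's threshold $t'$ is defined in the same way.

Call an instance \emph{good} if the random choices are typical, the welfare is at least $\OPT/(2-\epsilon)$, $a\ne t$ and $b\ne t'$. By $(*)$ and~(\ref{eq-ties}), for large $m$ each $\mathcal I_{\sigma\tau}(r,r')$ is good with probability at least $1-\eta$. For this instance define
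\[
x_{\sigma\tau}(r,r')=\Pr[a>t],\qquad y_{\sigma\tau}(r,r')=\Pr[b>t'] .
\]
The two events are disjoint, since only one bidder can receive $\star$.

We first show that a bidder's chance of buying $\star$ hardly depends on the \emph{other} bidder's hidden bit. This is the only step that uses the bound on communication.

\begin{lemma}\label{lem-hidden}
For all $r,r',\sigma,\tau$ we have $|x_{\sigma0}-x_{\sigma1}|\le\eta$ and $|y_{0\tau}-y_{1\tau}|\le\eta$.
\end{lemma}

\begin{proof}
By symmetry we treat $x$. Let $\tilde p_u(S)$ be $p_u(S)$ rounded up to a multiple of $\lambda$ if $p_u(S)\le P$, and $\infty$ otherwise. This rounded menu is determined by the families $\{S:p_u(S)>\pi\}$ for $\pi=0,\lambda,\dots,P$. By Lemma~\ref{lem-menus} it takes at most $2^D$ values.

Let $\tilde t$ be the threshold computed from $\tilde p_u$. Rounding never raises the utility of a bundle. A bundle of nonnegative utility costs at most $P$, so it loses at most $\lambda$. The best bundle without $\star$ has nonnegative utility, and if $a>t$ then so does the best bundle with $\star$. It follows that the events $a>t$ and $a>\tilde t$ can differ only when $|a-t|\le\lambda$. By~(\ref{eq-ties}) this has probability at most $3/Q=\eta/4$.

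Now condition on $\beta$, on Bob's list and on $\theta'$. Given $\beta$, the entries of the list are independent and identically distributed, whatever $j$ is. So $j$ is still uniform, and $G$ is uniform subject to $G_j=\tau$. Under this conditioning $u$, and hence $\tilde p_u$, is a function of $G$. Alice's valuation is generated from $\alpha=\alpha^j$ and $\beta$, using randomness independent of $(j,G)$. So the indicator of $a>\tilde t$ is a randomized function of $(j,\tilde p_u)$, and this function does not depend on $\tau$. By Lemma~\ref{lem-index} and~(\ref{eq-small}), changing $\tau$ changes $\Pr[a>\tilde t]$ by at most $\eta/2$. Adding the two rounding errors gives $\eta$.
\end{proof}

We measure the effect of a bidder's \emph{own} hidden bit by
\[
e(r,r')=x_{00}(r,r')-x_{10}(r,r')+2\eta,\qquad
e'(r,r')=y_{00}(r,r')-y_{01}(r,r')+2\eta .
\]
Raising one's own bit cannot lower one's threshold, so both quantities are positive. Call an index $r$ \emph{low} if $2\gamma+r\Delta<6$. The next lemma says that an informed bundle makes the bit matter at some larger value of $\star$.

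\begin{lemma}\label{lem-informed}
Let $r'$ be low and let $r,\tau$ be arbitrary. The probability that $\mathcal I_{0\tau}(r,r')$ is good and that Alice receives in it an informed bundle without $\star$ is at most
\[
\eta+\sum_{q=r+1}^Re(q,r').
\]
Symmetrically, if $r$ is low, the corresponding probability for Bob in $\mathcal I_{\sigma0}(r,r')$ is at most $\eta+\sum_{q=r'+1}^Re'(r,q)$.
\end{lemma}

\begin{proof}
Fix the random choices. In all the instances $\mathcal I_{\sigma\tau}(q,r')$, for $\sigma\in\{0,1\}$ and $0\le q\le R$, Bob has the same valuation, so Alice has the same menu. Let $t_\sigma$ be her threshold when her bit is $\sigma$, and let $a_q=2\gamma+(q+\theta)\Delta$. We always have $t_1\ge t_0$.

Suppose that the event in the statement occurs, and let $S$ be Alice's bundle. Then $a_r\le t_0$, and $S$ attains the first maximum in the definition of $t_0$. Since $\chi^i=\phi(\alpha)-\beta$ and $S$ is informed, changing $F_i$ from $0$ to $1$ raises $v(S)$ by at least $\gamma h(\gamma)=2\Delta$. Hence $t_1\ge t_0+2\Delta$.

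If $t_0\ge a_R$, then $\mathcal I_{0\tau}(R,r')$ is not good. Indeed, either $a_R=t_0$, or Alice does not receive $\star$ although $a_R\ge20$ and $b<7$, contrary to Lemma~\ref{lem-approx}(iii). This case has probability at most $\eta$.

Otherwise let $q$ be the least index with $a_q>t_0$. Then $r<q\le R$ and $t_0<a_q\le t_0+\Delta\le t_1$. For each fixed $q$, Lemma~\ref{lem-hidden} gives
\[
\Pr[t_0<a_q\le t_1]=x_{0\tau}(q,r')-x_{1\tau}(q,r')\le e(q,r').
\]
A union bound completes the proof.
\end{proof}

If Alice's bit matters, the special item is sometimes unsold, and then Bob's bundle is informed. This passes the effect from one bidder to the other.

\begin{lemma}\label{lem-step}
For all $r,r'$,
\[
e(r,r')\le5\eta+\sum_{q=r'+1}^Re'(r,q),\qquad
e'(r,r')\le5\eta+\sum_{q=r+1}^Re(q,r').
\]
\end{lemma}

\begin{proof}
By symmetry we prove the first inequality. Consider $\mathcal I_{10}(r,r')$. By Lemma~\ref{lem-hidden} and $x_{00}+y_{00}\le1$,
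\[
\Pr[a\le t\text{ and }b\le t']=1-x_{10}-y_{10}\ \ge\ 1-x_{10}-y_{00}-\eta\ \ge\ x_{00}-x_{10}-\eta .
\]
The right side equals $e(r,r')-3\eta$. A good instance has no ties. So with probability at least $e(r,r')-4\eta$ the instance is good and $\star$ is unsold.

If $r$ is not low, this event is impossible by Lemma~\ref{lem-approx}(ii), and $e(r,r')\le4\eta$. If $r$ is low, then by Lemma~\ref{lem-approx}(i) Bob receives an informed bundle without $\star$ whenever the event occurs. His bit is $0$, so Lemma~\ref{lem-informed} bounds the probability of the event by $\eta+\sum_{q>r'}e'(r,q)$.
\end{proof}

For $0\le\ell\le2R$, let $E_\ell$ be the largest of the numbers $e(r,r')$ and $e'(r,r')$ with $r+r'=\ell$. Lemma~\ref{lem-step} gives $E_\ell\le5\eta+\sum_{\ell'>\ell}E_{\ell'}$. By downward induction $E_\ell\le5\eta\cdot2^{2R-\ell}$, and so
\[
\sum_{\ell=1}^{2R}E_\ell\le5\eta\,(4^R-1).
\]

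Finally, consider $\mathcal I_{00}(0,0)$. Whenever it is good, both bundles are informed by Lemma~\ref{lem-approx}(i), and at least one of them does not contain $\star$. The index $0$ is low, so Lemma~\ref{lem-informed} applies to both bidders and gives
\[
1-\eta\ \le\ 2\bigl(\eta+5\eta(4^R-1)\bigr).
\]
Hence $1\le10\eta\cdot4^R=10/11$, a contradiction.
\end{proof}

\begin{corollary}
Consider any domain of valuations that contains $\mathcal V$. For every $n\ge2$ and every fixed $\epsilon>0$, a deterministic truthful mechanism for $n$ bidders with ratio $2-\epsilon$ uses $2^{\Omega(m)}$ bits. For $n=2$, the ratio $2$ is attained with one value query per bidder.
\end{corollary}

\begin{proof}
Fix the valuations of all but two bidders to zero, restrict the remaining two to $\mathcal V$, and apply Theorem~\ref{thm-det}. For the upper bound, a second-price auction for $M$ has welfare $\max\{v(M),u(M)\}\ge\OPT/2$.
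\end{proof}

\subsection{A Lower Bound for Universally Truthful Randomized Mechanisms}\label{sub-rand}

The proof above uses only constantly many distributions over instances. We can therefore apply Yao's principle~\cite{Yao}, as Mu'alem and Schapira~\cite{MS} did for scheduling.

\begin{theorem}\label{thm-rand}
For every $\epsilon\in(0,1)$ there is $\delta>0$ with the following property. If a universally truthful mechanism for two bidders with valuations in $\mathcal V$ has welfare at least $\OPT/(2-\epsilon)$ with probability at least $1-\delta$ on every instance, then it uses $2^{\Omega(m)}$ bits.
\end{theorem}

\begin{proof}
Let $\delta=\eta/(8(R+1)^2)$. For a deterministic mechanism, add up the $4(R+1)^2$ probabilities that appear in $(*)$. The expectation of this sum over the random choice of the mechanism is at most $\eta/2$. So some deterministic truthful mechanism in the support satisfies $(*)$, and the proof of Theorem~\ref{thm-det} applies to it.
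\end{proof}

\appendix
\section{Appendix}

\subsection{A Universally Truthful Mechanism for Two Submodular Bidders}\label{app-upper}

We give each bidder a random set of items for free. Her marginal values relative to this set bound what she will pay for any further item, so they are safe prices to offer to the other bidder. Bounding marginal values by means of a random sample is an idea familiar from parallel submodular maximization~\cite{KMVV}. Let $z=\sqrt2-1$, so that $2z+z^2=1$.

\medskip\noindent\textbf{Input:} Submodular valuations $v$ and $u$ on $M$.

\medskip\noindent\textbf{Output:} Two disjoint bundles and two payments.

\medskip\noindent\textbf{The Mechanism:}
\begin{enumerate}
\item Put each item independently into $X_A$, $X_B$ or $Y$, with probabilities $z$, $z$ and $z^2$ respectively.
\item Let $S\subseteq Y$ be a smallest set maximizing $v(X_A\cup S)-\sum_{x\in S}u(x\mid X_B)$. Alice receives $X_A\cup S$ and pays $\sum_{x\in S}u(x\mid X_B)$.
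\item Let $T\subseteq Y$ be a smallest set maximizing $u(X_B\cup T)-\sum_{x\in T}v(x\mid X_A)$. Bob receives $X_B\cup T$ and pays $\sum_{x\in T}v(x\mid X_A)$.
\end{enumerate}

\begin{theorem}\label{thm-upper}
The mechanism is universally truthful, and its expected welfare is at least $(2-\sqrt2)\OPT$. That is, its ratio is at most $1+1/\sqrt2$. On $\mathcal V$ it uses $O(m^2)$ bits.
\end{theorem}

\begin{proof}
Once the partition is fixed, each bidder receives a best bundle at prices that do not depend on her report. So the mechanism is universally truthful. Each bidder sends at most $m$ marginal values and one set.

If $x\in S$, then submodularity and the minimality of $S$ give
\[
v(x\mid X_A)\ge v\bigl(x\mid X_A\cup(S\setminus\{x\})\bigr)>u(x\mid X_B).
\]
If $x\in T$, the reverse strict inequality holds. Hence $S$ and $T$ are disjoint.

Let $(O_A,O_B)$ be an optimal partition of $M$. Alice could choose $Y\cap O_A$ and Bob could choose $Y\cap O_B$. Payments are nonnegative, so the welfare is at least the sum of the utilities from these two choices. Collecting the terms in $v$ and in $u$, this sum is $W_v+W_u$, where
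\[
W_u=u\bigl(X_B\cup(Y\cap O_B)\bigr)-\sum_{x\in Y\cap O_A}u(x\mid X_B)
\]
and $W_v$ is defined symmetrically. It suffices to show that $\E W_u\ge(1-z)\,u(O_B)$.

We use the following sampling lemma~\cite{FMV}: if $f$ is submodular and $O'$ contains each element of $O$ independently with probability $q$, then $\E f(O')\ge qf(O)+(1-q)f(\emptyset)$. Let $X'=X_B\cap O_A$. Each item of $O_B$ lies in $X_B\cup Y$ with probability $1-z$, independently of the other items. Conditioning on $X'$ and taking $f(\cdot)=u(X'\cup\cdot)$, we get
\begin{equation}\label{eq-gain}
\E\,u\bigl(X_B\cup(Y\cap O_B)\bigr)\ge(1-z)\,u(O_B)+z\,\E\,u(X').
\end{equation}

Next, the position of an item $x$ is independent of $X_B\setminus\{x\}$, and $\Pr[x\in Y]=z\Pr[x\in X_B]$. Therefore
\begin{equation}\label{eq-loss}
\E\sum_{x\in Y\cap O_A}u(x\mid X_B)=z\,\E\sum_{x\in X'}u\bigl(x\mid X_B\setminus\{x\}\bigr)\le z\,\E\,u(X').
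\end{equation}
For the last inequality, order $X'$ arbitrarily. By submodularity, each term is at most the marginal value of $x$ relative to its predecessors in $X'$, and these marginal values sum to $u(X')$.

Subtracting~(\ref{eq-loss}) from~(\ref{eq-gain}) gives $\E W_u\ge(1-z)\,u(O_B)$, and $1-z=2-\sqrt2$.
\end{proof}

\end{document}
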